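\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand\Ex{{\mathbb E}}
\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\cA{{\mathcal A}}
\newcommand\cI{{\mathcal I}}
\newcommand\cJ{{\mathcal J}}
\newcommand\cM{{\mathcal M}}
\newcommand\cP{{\mathcal P}}
\newcommand\cS{{\mathcal S}}
\newcommand\bra[1]{\langle #1 \rangle}
\newcommand\ov{\overline}
\newcommand\un{\underline}
\DeclareMathOperator{\DP}{DP}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Spherical integrals and the Markov--Krein transform]{Spherical integrals of full rank at every temperature and the Markov--Krein transform}
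\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the large $N$ behavior of the multivariate Bessel function, the general $\beta$ version of the Harish-Chandra--Itzykson--Zuber integral, when both arguments have full rank. At high temperature, $N\beta/2\to c$, the limit is given by a system of two equations built from Dirichlet processes and the Markov--Krein transform. For bounded spectra, the system gives the logarithm of the Bessel function up to an error bounded uniformly in $N$ and $\beta$. We deduce the mean-field limit of beta Dyson's Brownian motions conditioned on both endpoints. When $N\beta\to\infty$, at any speed, the same method proves convergence to the limit of Matytsin, Guionnet and Zeitouni and gives a static formula for it.
\end{abstract}

\maketitle

\section{Introduction}

Fix $c>0$ and write $\bra{\mu,f}=\int f\,d\mu$. For a probability measure $\mu$ on $\R$ with a finite logarithmic moment, the Markov--Krein transform $\cM_c(\mu)$ is the probability measure characterized by
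\begin{equation}\label{MKR}
\bra{\cM_c(\mu),(z-x)^{-c}}=\exp\big(-c\bra{\mu,\log(z-x)}\big),\qquad z\in\C\setminus\R .
\end{equation}
It has a probabilistic meaning. Given a finite measure $\alpha$, a random probability measure $P$ is a Dirichlet process, $P\sim\DP(\alpha)$, if for every finite partition $(A_l)$ the vector $(P(A_l))$ has the Dirichlet distribution with parameters $(\alpha(A_l))$. When $P\sim\DP(c\mu)$, the mean $Y(P)=\bra{P,x}$ has law $\cM_c(\mu)$ \cite{CR}.

For $c=1$ the relation can be inverted at every compactly supported probability measure $P$, if we allow the answer to be a distribution \cite{Kerov}. That is, there is a functional $\tau_P$, defined on absolutely continuous functions, such that
\[
G_P(z):=\bra{P,(z-x)^{-1}}=\exp\big(-\bra{\tau_P,\log(z-x)}\big).
\]
This paper is about the random functional $\tau_P$ for $P\sim\DP(c\nu)$.

The following example explains why it appears. Let $\beta>0$, $k=\beta/2$ and $c=Nk$. For $x\in\R^N$ put $L_x=N^{-1}\sum_j\delta_{x_j}$. If $w$ has the Dirichlet distribution with parameters $(k,\dots,k)$, then $P=\sum_jw_j\delta_{x_j}\sim\DP(cL_x)$. The zeros $y=(y_1,\dots,y_{N-1})$ of the polynomial $\sum_jw_j\prod_{l\ne j}(z-x_l)$ interlace $x$, and
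\begin{equation}\label{tau-finite}
\tau_P=\sum_{j=1}^N\delta_{x_j}-\sum_{j=1}^{N-1}\delta_{y_j},\qquad Y(P)=\sum_jx_j-\sum_jy_j .
\end{equation}
The multivariate Bessel function $B_N(a,x)$ is generated from $B_1(a,x)=e^{ax}$ by these zeros \cite{OO,GK,BGCG}:
\begin{equation}\label{corner}
B_N\big((u,b),x\big)=\Ex\big[e^{uY(P)}B_{N-1}(b,y)\big],\qquad u\in\R,\ b\in\R^{N-1}.
\end{equation}
For $\beta=1,2$ it is the spherical integral $\int\exp\Tr(\diag(a)U\diag(x)U^*)\,dU$ over the orthogonal or the unitary group. For every $\beta$ it gives the transition density of beta Dyson's Brownian motions.

At high temperature, that is, with $c$ fixed, the behavior of $B_N(a,x)$ is known when $a$ has boundedly many nonzero entries. The limit is then a product of Laplace transforms of a Markov--Krein transform \cite{BGCG,MP,Zhang}. This led to the $c$-convolution, whose positivity was recently proved by Mergny \cite{Mergny}. Nakano, Trinh and Trinh \cite{NTT} showed that the same transform linearizes the mean-field limit of Dyson's Brownian motions.

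The case where both $a$ and $x$ have full rank is the one needed for large deviations, for bridges and for models with several matrices. At fixed temperature it was solved by Matytsin \cite{Matytsin} and by Guionnet and Zeitouni \cite{GZ} for $\beta=1,2$; see \cite{GH,HM} for $\beta\ge1$. Their answer is a variational problem over paths of measures, studied numerically in \cite{MM}. To our knowledge, the corresponding problem at high temperature was open. Partial large deviation bounds in that regime are due to Fontbona \cite{Fontbona}.

We solve this problem by a system of equations with no time variable.

\begin{theorem}\label{thm:system}
Let $\mu,\nu$ be compactly supported probability measures and let $c>0$. The system
\begin{equation}\label{system}
\begin{aligned}
e^{\chi(u)}&=\Ex\exp\big(uY(P)-\bra{\tau_P,\phi}\big),&& P\sim\DP(c\nu),\\
e^{\phi(v)}&=\Ex\exp\big(vY(Q)-\bra{\tau_Q,\chi}\big),&& Q\sim\DP(c\mu),
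\end{aligned}
\end{equation}
has a solution $\phi,\chi\in C^1(\R)$. It is unique up to adding a constant to $\phi$ and subtracting it from $\chi$. If the two equations are iterated alternately, the derivatives converge geometrically, at a rate which does not depend on $c$.
\end{theorem}

We call \eqref{system} the \emph{Markov--Krein system} of $(\mu,\nu)$. Define
\[
\cS_c(\mu,\nu)=\bra{\nu,\phi}+\bra{\mu,\chi},\qquad
\cI_c(\mu,\nu)=\frac1c\int_0^c\cS_s(\mu,\nu)\,ds .
\]
Below, $W_1$ and $W_2$ are the Wasserstein distances, and $D_t\mu$ is the image of $\mu$ under $x\mapsto tx$.

\begin{theorem}\label{thm:main}
For every $R\ge1$ there is a constant $C=C(R)$ with the following property. Let $N\ge1$, $\beta>0$, $c=N\beta/2$ and $a,x\in[-R,R]^N$, and let $(\phi,\chi)$ solve the Markov--Krein system of $(L_a,L_x)$. Then
\begin{equation}\label{main1}
\big|\log B_N(a,x)-N\,\cI_c(L_a,L_x)\big|\le C,
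\end{equation}
and, for all $i$ and $j$,
\begin{equation}\label{main2}
\big|\partial_{a_i}\log B_N(a,x)-\chi'(a_i)\big|\le\frac CN,\qquad
\big|\partial_{x_j}\log B_N(a,x)-\phi'(x_j)\big|\le\frac CN .
\end{equation}
Moreover, $\cI_c$ extends $W_2$-continuously to measures with finite second moments. If $N\beta/2\to c\in(0,\infty)$, and $L_a\to\mu$, $L_x\to\nu$ in $W_2$, then $N^{-1}\log B_N(a,x)\to\cI_c(\mu,\nu)$.
\end{theorem}

The spectra may have atoms, gaps and outliers. We also show that $t\mapsto\cI_c(\mu,D_t\nu)$ is real analytic for compactly supported $\mu,\nu$, so there is no phase transition.

Two special cases of \eqref{system} are familiar. If $\mu=\delta_0$, then $\phi$ is constant and $e^{\chi-\chi(0)}$ is the Laplace transform of $\cM_c(\nu)$, which is the low rank result quoted above. As $c\to0$, both $P$ and $\tau_P$ become $\delta_X$ with $X\sim\nu$. Then \eqref{system} becomes Schr\"odinger's system from entropic optimal transport \cite{Leonard}, which is known to govern large permanents \cite{Mukherjee}.

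Our next result concerns eigenvalue processes. For $r\ge0$, let $\tau_{Q,r}$ be the functional determined by $1-rG_Q(z)=\exp\bra{\tau_{Q,r},\log(z-x)}$.

\begin{theorem}\label{thm:bridge}
Let $\beta=2c/N$. Let $a,x\in[-R,R]^N$ satisfy $L_a\to\mu$ and $L_x\to\nu$ weakly, and let $(\phi,\chi)$ solve \eqref{system}. Let $\lambda(t)$, $0\le t\le1$, be the bridge of beta Dyson's Brownian motions from $a$ to $x$. Then for $0<t<1$ the measure $L_{\lambda(t)}$ converges weakly, in probability, to a deterministic probability measure $\mu_t$. It is characterized by
\begin{equation}\label{bridge}
\bra{\cM_c(\mu_t),e^{sx}}=e^{t(1-t)s^2/2}\;\Ex\exp\big((1-t)sY(Q)+\bra{\tau_{Q,ts},\chi}\big),\qquad s\ge0,
\end{equation}
where $Q\sim\DP(c\mu)$.
\end{theorem}

For $x=0$ the function $\chi$ is constant, and the bridge is a rescaled time change of the unconditioned process. In that case \eqref{bridge} reduces to the theorem of \cite{NTT}, which says that the Markov--Krein transform of the limit evolves as the law of a Brownian motion. We also obtain the large deviation principle for the endpoint (Corollary~\ref{cor:LDP}).

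Finally, the method reaches beyond high temperature. Let $\KL(\nu|P)=\int\log(d\nu/dP)\,d\nu$ be the relative entropy, and let $\cP(I)$ be the set of probability measures on $I$.

\begin{theorem}\label{thm:low}
{\rm(i)} Let $\beta=\beta_N>0$ be any sequence with $c_N=N\beta_N/2\to\infty$, and let $L_a\to\mu$, $L_x\to\nu$ in $W_2$. Then the following limits exist and agree:
\[
\lim_{N\to\infty}\frac{\log B_N(c_Na,x)}{Nc_N}=\lim_{c\to\infty}\frac{\cI_c(D_c\mu,\nu)}{c}=:\cI_\infty(\mu,\nu).
\]
{\rm(ii)} Suppose that $\mu$ and $\nu$ are equivalent to the Lebesgue measure on compact intervals $J$ and $I$. Then the system
\begin{equation}\label{system-infty}
\begin{aligned}
\chi(u)&=\max_{P\in\cP(I)}\big\{uY(P)-\bra{\tau_P,\phi}-\KL(\nu|P)\big\},&&u\in J,\\
\phi(v)&=\max_{Q\in\cP(J)}\big\{vY(Q)-\bra{\tau_Q,\chi}-\KL(\mu|Q)\big\},&&v\in I,
\end{aligned}
\end{equation}
has a Lipschitz solution, unique in the sense of Theorem~{\rm\ref{thm:system}}, and
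\begin{equation}\label{static}
2\,\cI_\infty(\mu,\nu)=\bra{\nu,\phi}+\bra{\mu,\chi}+\bra{\nu,x\phi'}.
\end{equation}
\end{theorem}

Taking $\beta=2$ shows that $\cI_\infty$ is the limit of \cite{Matytsin,GZ}. Part (i) also covers $1/N\ll\beta\ll1$ and $\beta\to\infty$. The static descriptions of $\cI_\infty$ that we know from the physics literature are formal, and use a pair of mutually inverse analytic functions \cite{Matytsin,ZZ}. We do not address the positivity of $\beta$-addition at finite $N$.

The proofs rest on one observation. For every $\beta>0$, the zeros $y$ in \eqref{corner} satisfy the FKG inequality. Hence the map $\phi'\mapsto\chi'$ in \eqref{system} reverses order, and this makes it a contraction in $L^1$. The passage from order to contraction is an idea of Crandall and Tartar \cite{CT}. We then apply \eqref{corner} alternately in $a$ and in $x$, and trap the gradient of $\log B_N$ between two barriers, much as in the correlation decay method \cite{Weitz}.

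Section~\ref{sect:system} studies the contraction. Theorems~\ref{thm:system} and \ref{thm:main} are proved in Section~\ref{sect:Bessel}, Theorem~\ref{thm:bridge} in Section~\ref{sect:Dyson}, and Theorem~\ref{thm:low} in Section~\ref{sect:low}.

\section{The Markov--Krein system}\label{sect:system}

\subsection{Monotonicity and contraction}
Let $I=[x_-,x_+]$. For $P\in\cP(I)$ there is a unique $\eta_P\in L^\infty(I)$, the spectral shift function, such that $0\le\eta_P\le1$ and
\begin{equation}\label{eta}
(z-x_-)G_P(z)=\exp\int_I\frac{\eta_P(y)}{z-y}\,dy,\qquad z\in\C\setminus I;
\end{equation}
see \cite{Kerov}. For $p\in L^1(I)$ set $H_p(P)=\int_Ip\,\eta_P$. The precise definition of $\tau_P$ is
\[
\bra{\tau_P,f}=f(x_-)+H_{f'}(P),
\]
and it does not change when $I$ is enlarged. By \eqref{eta}, the moments of $\eta_P$ are polynomials in those of $P$. Since $|H_p|\le\|p\|_{L^1}$ and polynomials are dense in $L^1(I)$, every $H_p$ is weakly continuous on $\cP(I)$.

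Let $\alpha\ne0$ be a finite measure on $I$. Denote by $\Ex_{p,u}$ the expectation under $\DP(\alpha)$ reweighted by $e^{uY-H_p}$ and normalized. Define
\[
T_\alpha p(u)=\Ex_{p,u}[Y]=\partial_u\log\Ex\, e^{uY-H_p}.
\]
This function takes values in $I$. Differentiating \eqref{system} gives $\chi'=T_{c\nu}\phi'$ and $\phi'=T_{c\mu}\chi'$.

For $x\in I^N$ put $\alpha_x=k\sum_j\delta_{x_j}$. We write $y\prec x$ if $y\in\R^{N-1}$ and, after sorting both vectors, $x_j\le y_j\le x_{j+1}$ for all $j$. The sorted vectors $y\prec x$ form a box. Note that deleting one entry of $x$ produces a vector $y\prec x$.

\begin{lemma}\label{lem:FKG}
Let $x\in I^N$, and let $P$ and $y$ be as in \eqref{tau-finite}. Let $p\in L^1(I)$ have primitive $\phi$, and let $V$ be a continuous function on the box $\{y\prec x\}$. If $V(y)-\sum_j\phi(y_j)$ is non-increasing in each $y_j$, then
\[
\frac{\Ex[Ye^{uY+V(y)}]}{\Ex[e^{uY+V(y)}]}\ge T_{\alpha_x}p(u),\qquad u\in\R .
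\]
If it is non-decreasing in each $y_j$, the opposite inequality holds.
\end{lemma}

\begin{proof}
The coordinates $y_j$ with $x_j=x_{j+1}$ are deterministic. By the Dixon--Anderson formula \cite[\S4.2]{Forrester}, the others have a joint density of the form
\[
\prod_{i<j}(y_j-y_i)\prod_j\omega(y_j)
\]
on a product of disjoint intervals. By \eqref{tau-finite}, the weight $e^{uY-H_p}$ is a constant multiple of $\prod_je^{\phi(y_j)-uy_j}$, so reweighting only changes $\omega$. Since $\partial_i\partial_j\log(y_j-y_i)>0$, the reweighted density is log-supermodular. By the FKG inequality for densities \cite{KR}, any two bounded non-increasing functions are then non-negatively correlated under $\Ex_{p,u}$.

Put $W=V-\sum_j\phi(y_j)$. The ratio in the statement equals $\Ex_{p,u}[Ye^W]/\Ex_{p,u}[e^W]$, and $Y$ is decreasing in each $y_j$. Both claims follow.
\end{proof}

\begin{lemma}\label{lem:T}
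Let $p_0,p_1\in L^1(I)$ and let $J=[u_-,u_+]$. For every $\alpha$ the following hold.
\begin{itemize}
\item[\rm(i)] If $p_0\le p_1$, then $T_\alpha p_0\ge T_\alpha p_1$.
\item[\rm(ii)] $|T_\alpha p_0(u)-T_\alpha p_1(u)|\le|I|\,\|p_0-p_1\|_{L^1(I)}$ for all $u\in\R$.
\item[\rm(iii)] $\|T_\alpha p_0-T_\alpha p_1\|_{L^1(J)}\le(1-e^{-|I||J|})\,\|p_0-p_1\|_{L^1(I)}$.
\end{itemize}
\end{lemma}

\begin{proof}
For $\alpha=\alpha_x$, part (i) is Lemma~\ref{lem:FKG} with $p=p_1$ and $V=\sum_j\int^{y_j}p_0$. A general $\alpha$ is a weak limit of such measures with the same total mass. The laws of the Dirichlet processes then converge (see \eqref{D1} below), and $Y,H_p$ are bounded and continuous. So (i) passes to the limit.

Put $h=p_1-p_0$ and $p_s=p_0+sh$. The derivative $\partial_sT_\alpha p_s(u)$ is minus the covariance of $Y$ and $H_h$ under $\Ex_{p_s,u}$. This gives (ii).

For (iii), suppose first that $h\ge0$. By (i), the left side equals
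\[
\Big[\log\Ex\, e^{uY-H_{p_0}}-\log\Ex\, e^{uY-H_{p_1}}\Big]_{u=u_-}^{u=u_+}
=\int_0^1\big(\Ex_{p_s,u_+}[H_h]-\Ex_{p_s,u_-}[H_h]\big)\,ds .
\]
The law at $u_-$ has density at least $e^{-|I||J|}$ with respect to the law at $u_+$, and $0\le H_h\le\|h\|_{L^1}$. This proves (iii) when $h\ge0$. In general, (i) places both $T_\alpha p_0$ and $T_\alpha p_1$ between $T_\alpha(p_0\vee p_1)$ and $T_\alpha(p_0\wedge p_1)$, and we apply the first case to this pair.
\end{proof}

\subsection{Dependence on the measures}
For the rest of this section and in Section~\ref{sect:Bessel}, we take $I=J=[-R,R]$ with $R\ge1$ and set $\kappa=1-e^{-4R^2}$. Constants $C$, including those implicit in $O(\cdot)$, depend only on $R$.

Let $\cA$ be the set of functions which are real on $\R$, holomorphic near the strip $|\operatorname{Im}z|\le1/R$, and bounded on that strip by $2R+1$. We have
\[
T_\alpha p(u+iv)=\frac{\Ex_{p,u}[Ye^{ivY}]}{\Ex_{p,u}[e^{ivY}]},
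\]
and for $|v|\le1/R$ the denominator has real part at least $\cos1>1/2$. Therefore
\begin{equation}\label{inA}
T_\alpha p+\varepsilon\in\cA\qquad\text{for all }p\in L^1(I),\ \varepsilon\in[-1,1].
\end{equation}

Let $d(\alpha,\tilde\alpha)$ be the infimum of $\Ex\,W_1(P,\tilde P)$ over all couplings of $P\sim\DP(\alpha)$ and $\tilde P\sim\DP(\tilde\alpha)$. It satisfies the triangle inequality, and
\begin{equation}\label{D1}
d(c\nu,c\tilde\nu)\le W_1(\nu,\tilde\nu),\qquad
d(\alpha,\tilde\alpha)\le2R\Big(1-\frac{\alpha(I)}{\tilde\alpha(I)}\Big)\quad\text{if }\alpha\le\tilde\alpha .
\end{equation}
For the first bound, take the two marginals of a $\DP(c\pi)$ process, where $\pi$ is an optimal coupling of $\nu$ and $\tilde\nu$. For the second, write $\tilde P=UP+(1-U)P'$, where $P'\sim\DP(\tilde\alpha-\alpha)$ and $U$ is an independent beta variable of mean $\alpha(I)/\tilde\alpha(I)$.

If $x\in I^M$ and $y\prec x$, we can pass from $x$ to $y$ by deleting the largest entry and moving the others by at most $2R$ in total. Thus \eqref{D1} gives, for every $k$,
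\begin{equation}\label{D2}
d(\alpha_x,\alpha_y)\le\frac{2R}M+\frac{2R}{M-1}\le\frac{6R}M .
\end{equation}

\begin{lemma}\label{lem:Lip}
If $p\in\cA$, then $|H_p(P)-H_p(\tilde P)|\le CW_1(P,\tilde P)$. Consequently,
\[
\sup_{u\in I}|T_\alpha p(u)-T_{\tilde\alpha}p(u)|\le C_1\,d(\alpha,\tilde\alpha),\qquad C_1=C_1(R).
\]
\end{lemma}

\begin{proof}
Let $\Gamma$ be the curve at distance $1/R$ from $I$, and let $E_P(z)$ be the integral in \eqref{eta}. Cauchy's formula gives $H_p(P)=\frac1{2\pi i}\oint_\Gamma p(z)E_P(z)\,dz$. On $\Gamma$ we have $|G_P|\ge e^{-2R^2}/(2R+1)$ by \eqref{eta}, and $|G_P-G_{\tilde P}|\le R^2W_1(P,\tilde P)$. Along the segment $P_s=(1-s)P+s\tilde P$ we have $\partial_sE_{P_s}=(G_{\tilde P}-G_P)/G_{P_s}$, and the first claim follows.

Hence $e^{uY-H_p}$ and $Ye^{uY-H_p}$ are bounded Lipschitz functions of $P$, and the former is bounded away from zero. This gives the second claim.
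\end{proof}

Let $\alpha,\alpha^*$ be two nonzero finite measures on $I$. By Lemma~\ref{lem:T}(iii) and Banach's theorem, the equations
\begin{equation}\label{pq}
q=T_\alpha p,\qquad p=T_{\alpha^*}q
\end{equation}
have exactly one solution in $L^1(I)\times L^1(I)$, and alternating iteration converges to it at rate $\kappa$. By \eqref{inA}, $p$ and $q$ belong to $\cA$. With any primitives $\phi$ of $p$ and $\chi$ of $q$, set
\begin{align*}
\Theta(u,v)&=\log\Ex\exp\big(uY(P)-\bra{\tau_P,\phi}+\phi(v)\big),&&P\sim\DP(\alpha),\\
\Theta^*(u,v)&=\log\Ex\exp\big(vY(Q)-\bra{\tau_Q,\chi}+\chi(u)\big),&&Q\sim\DP(\alpha^*).
\end{align*}
These functions do not depend on the choice of primitives, and they are bounded by $C$ on $I^2$. Both have gradient $(q(u),p(v))$, so they differ by a constant.

\begin{lemma}\label{lem:stable}
If $(\alpha,\alpha^*)$ is replaced by $(\tilde\alpha,\tilde\alpha^*)$, then $p,q$ on $I$ and $\Theta,\Theta^*$ on $I^2$ change by at most $C\delta$ in the supremum norm, where $\delta=d(\alpha,\tilde\alpha)+d(\alpha^*,\tilde\alpha^*)$.
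\end{lemma}

\begin{proof}
Lemmas~\ref{lem:T}(iii) and \ref{lem:Lip} give $\|q-\tilde q\|_{L^1}\le\kappa\|p-\tilde p\|_{L^1}+C\delta$, and the same inequality with $p$ and $q$ exchanged. So both $L^1$ distances are at most $C\delta$. The uniform bounds for $p,q$ now follow from Lemmas~\ref{lem:T}(ii) and \ref{lem:Lip}. Those for $\Theta,\Theta^*$ follow from $|H_p-H_{\tilde p}|\le\|p-\tilde p\|_{L^1}$ and the first claim of Lemma~\ref{lem:Lip}.
\end{proof}

\section{Bessel functions at high temperature}\label{sect:Bessel}

Write $F_N=\log B_N$, and let $|\cdot|$ be the Euclidean norm. We use the following standard facts \cite{OO,Rosler98}. The function $F_N$ is smooth and is invariant under permutations of $a$ and under permutations of $x$. It satisfies
\[
F_N(a,x)=F_N(x,a),\qquad F_N(ta,x)=F_N(a,tx),\qquad F_N(0,x)=0 .
\]
Moreover, $B_N(\cdot,x)$ is the Laplace transform of a probability measure on the convex hull of the permutations of $x$ \cite{Rosler99}. Hence $F_N$ is convex in $a$, and
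\begin{equation}\label{apriori}
\min_jx_j\le\partial_{a_i}F_N(a,x)\le\max_jx_j,\qquad|\nabla_aF_N(a,x)|\le|x| .
\end{equation}

\subsection{The gradient}

\begin{proposition}\label{prop:gradient}
Let $k>0$ and $a,x\in I^N$, and let $(p,q)$ solve \eqref{pq} for $(\alpha,\alpha^*)=(\alpha_x,\alpha_a)$. Then $|\partial_{a_i}F_N(a,x)-q(a_i)|\le C/N$ and $|\partial_{x_j}F_N(a,x)-p(x_j)|\le C/N$.
\end{proposition}

\begin{proof}
Put $m=\lceil\sqrt N\rceil$ and $\varepsilon_r=12RC_1r/N$. By \eqref{apriori} we may assume that $N$ is large in terms of $R$, so that $m+1\le N/2$, $\varepsilon_m\le1$ and $\kappa^{m-1}\le1/N$. Write $y\prec_rx$ if $y\in I^{N-r}$ is reached from $x$ by $r$ steps of the relation $\prec$. By \eqref{D2} and Lemma~\ref{lem:Lip},
\begin{equation}\label{shift}
|T_{\alpha_y}f-T_{\alpha_x}f|\le\varepsilon_r\ \text{ on }I\qquad\text{if }f\in\cA,\ y\prec_rx,\ r\le m .
\end{equation}
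The same holds with $a$ in place of $x$.

Step 1: the barriers. Start from the constants $\ov p_m=\ov q_m=R$ and $\un p_m=\un q_m=-R$. For $r=m-1,\dots,0$ define
\begin{align*}
\ov q_r&=T_{\alpha_x}\un p_{r+1}+\varepsilon_r,&\un q_r&=T_{\alpha_x}\ov p_{r+1}-\varepsilon_r,\\
\ov p_r&=T_{\alpha_a}\un q_{r+1}+\varepsilon_r,&\un p_r&=T_{\alpha_a}\ov q_{r+1}-\varepsilon_r .
\end{align*}
All these functions belong to $\cA$, by \eqref{inA}. We claim that for $0\le r\le m$ and $u,v\in I$,
\begin{align}
\un q_r(u)&\le\partial_uF_{N-r}\big((u,b),y\big)\le\ov q_r(u)&&\text{if }b\prec_{r+1}a,\ y\prec_rx,\label{barq}\\
\un p_r(v)&\le\partial_vF_{N-r}\big(b,(v,y)\big)\le\ov p_r(v)&&\text{if }b\prec_ra,\ y\prec_{r+1}x.\label{barp}
\end{align}

Step 2: proof of the claim. For $r=m$ it is \eqref{apriori}. Assume it for $r+1$, and take $b\prec_{r+1}a$ and $y\prec_rx$. For $y'\prec y$ let $V(y')=F_{N-r-1}(b,y')$. Deleting $y'_j$ from $y'$ leaves a vector $y''\prec_{r+2}x$. So \eqref{barp} at level $r+1$ gives
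\[
\un p_{r+1}(y'_j)\le\partial_jV(y')\le\ov p_{r+1}(y'_j).
\]
By \eqref{corner}, the derivative in \eqref{barq} is the ratio in Lemma~\ref{lem:FKG} for this $V$, with $y$ in place of $x$. Hence
\[
T_{\alpha_y}\ov p_{r+1}(u)\le\partial_uF_{N-r}\big((u,b),y\big)\le T_{\alpha_y}\un p_{r+1}(u).
\]
Together with \eqref{shift}, this is \eqref{barq}. Exchanging the two arguments of $F$ gives \eqref{barp}.

Step 3: the barriers close. Let $e_r$ be the largest of the $L^1(I)$ norms of $\ov p_r-p$, $\un p_r-p$, $\ov q_r-q$ and $\un q_r-q$. Then $e_m\le4R^2$, and Lemma~\ref{lem:T}(iii) gives $e_r\le\kappa e_{r+1}+2R\varepsilon_r$. Thus
\[
e_1\le4R^2\kappa^{m-1}+\frac CN\sum_{r\ge1}r\kappa^{r-1}\le\frac CN .
\]
Since $\varepsilon_0=0$, Lemma~\ref{lem:T}(ii) shows that the four barriers at level $0$ are uniformly within $C/N$ of $p$ or $q$. Now use \eqref{barq} with $r=0$, $u=a_i$, and $b$ equal to $a$ without its $i$th entry. The bound for $\partial_{x_j}F_N$ follows in the same way from \eqref{barp}.
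\end{proof}

\subsection{Adding one particle}

\begin{lemma}\label{lem:step}
Let $N\ge2$ and $a,x\in I^N$, not necessarily sorted. Let $a^-,x^-$ consist of their first $N-1$ entries, and let $\Theta,\Theta^*$ correspond to $(\alpha_x,\alpha_a)$. Then
\[
F_N(a,x)-F_{N-1}(a^-,x^-)=\Theta(a_N,x_N)+O(1/N)=\Theta^*(a_N,x_N)+O(1/N).
\]
\end{lemma}

\begin{proof}
By \eqref{corner}, the left side equals
\begin{equation}\label{ratio}
\log\Ex\exp\big(a_NY(P)+F_{N-1}(a^-,y)-F_{N-1}(a^-,x^-)\big).
\end{equation}
After sorting, $y$ and $x^-$ both lie in the box $\{y\prec x\}$, whose side lengths add up to at most $2R$. On this box $\partial_{y_j}F_{N-1}(a^-,y)=p(y_j)+O(1/N)$, by Proposition~\ref{prop:gradient}, Lemma~\ref{lem:stable} and \eqref{D2}. Integrating and using \eqref{tau-finite}, we get
\[
F_{N-1}(a^-,y)-F_{N-1}(a^-,x^-)=\phi(x_N)-\bra{\tau_P,\phi}+O(1/N).
\]
This proves the first equality. The second follows by symmetry.
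\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:system}}]
Choose $R$ so that $I$ contains both supports. Take $k=c/N$ and $a,x\in I^N$ with $L_a\to\mu$ and $L_x\to\nu$. By Lemma~\ref{lem:step}, the constant $\Theta-\Theta^*$ attached to $(\alpha_x,\alpha_a)$ tends to zero. By Lemma~\ref{lem:stable} and \eqref{D1}, we conclude that $\Theta=\Theta^*$ for $(\alpha,\alpha^*)=(c\nu,c\mu)$.

The functions $p,q$ extend to $\R$ through \eqref{pq}. Choose their primitives so that $\Theta(u,v)=\chi(u)+\phi(v)$. This identity is the first equation of \eqref{system}, and $\Theta^*(u,v)=\chi(u)+\phi(v)$ is the second.

Conversely, the derivatives of any solution satisfy \eqref{pq}, so they are $p$ and $q$. The first equation then fixes the sum of the two additive constants. The convergence of the iteration is given by Lemma~\ref{lem:T}(ii) and (iii).
\end{proof}

\subsection{The free energy}

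\begin{proof}[Proof of Theorem~{\rm\ref{thm:main}}]
The bounds \eqref{main2} are Proposition~\ref{prop:gradient}. For $\mu,\nu\in\cP(I)$, let $(\phi_t,\chi_t)$ solve the system of $(\mu,D_t\nu)$, and put
\begin{equation}\label{Itilde}
\tilde\cI_c(\mu,\nu)=\int_0^1\bra{\nu,x\,\phi_t'(tx)}\,dt .
\end{equation}
This is continuous in $(\mu,\nu)$ by Lemma~\ref{lem:stable}. From $F_N(a,x)=\int_0^1\sum_jx_j(\partial_{x_j}F_N)(a,tx)\,dt$ and \eqref{main2} we obtain
\begin{equation}\label{FI}
F_N(a,x)=N\tilde\cI_c(L_a,L_x)+O(1).
\end{equation}

To prove \eqref{main1}, it remains to show that $\tilde\cI_c=\cI_c$. Let $a_1,a_2,\dots$ and $x_1,x_2,\dots$ be independent samples from $\mu$ and $\nu$, and let $k=c/N$. By \eqref{FI}, $N^{-1}\Ex F_N\to\tilde\cI_c(\mu,\nu)$.

Now add the particles one at a time, keeping $k$ fixed. Let $\delta_n$ be the expected sum of the $W_1$ distances from the empirical measures of the first $n$ samples to $\mu$ and $\nu$. By Lemmas~\ref{lem:step} and \ref{lem:stable}, the $n$th increment has expectation $\cS_{nk}(\mu,\nu)+O(1/n+\delta_n)$. The function $s\mapsto\cS_s(\mu,\nu)$ is bounded, and it is continuous on $(0,\infty)$ by \eqref{D1}. Since $\delta_n\to0$,
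\[
\frac1N\Ex F_N=\frac1N\sum_{n=1}^N\cS_{nc/N}(\mu,\nu)+o(1)\longrightarrow\cI_c(\mu,\nu).
\]
Hence $\tilde\cI_c=\cI_c$.

Finally, \eqref{apriori} shows that $N^{-1}F_N$ is a Lipschitz function of $(L_a,L_x)$ for $W_2$ on sets with bounded second moments, uniformly in $N$ and $\beta$. So is its limit $\cI_c$, which therefore extends by continuity. The last assertion of the theorem follows from \eqref{main1} by truncating $a$ and $x$.
\end{proof}

\begin{proposition}
For compactly supported $\mu,\nu$, the function $t\mapsto\cI_c(\mu,D_t\nu)$ is real analytic on $\R$.
\end{proposition}

\begin{proof}
Put $p_t(x)=\phi_t'(tx)$. Since $\bra{\tau_{D_tP},f}=\bra{\tau_P,f(t\,\cdot)}$, the function $p_t$ is the first component of a fixed point of
\[
(p,q)\longmapsto\big(T_{c\mu}(tq)(t\,\cdot),\ T_{c\nu}(tp)(t\,\cdot)\big).
\]
As a function of $(t,p,q)\in\R\times L^1(I)^2$ with values in $C(I)^2$, this map is real analytic. By Lemma~\ref{lem:T}(iii) with $J=tI$, it contracts $L^1(I)^2$ by the factor $1-e^{-4|t|R^2}$. The implicit function theorem shows that $t\mapsto p_t$ is analytic in $L^1(I)$, and hence in $C(I)$. By \eqref{Itilde}, $\cI_c(\mu,D_t\nu)=\int_0^t\bra{\nu,xp_s}\,ds$.
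\end{proof}

\section{Beta Dyson's Brownian motions}\label{sect:Dyson}

The process is the solution of
\[
d\lambda_i=db_i+\frac\beta2\sum_{j\ne i}\frac{dt}{\lambda_i-\lambda_j},\qquad\lambda_1\le\dots\le\lambda_N,
\]
where the $b_i$ are independent standard Brownian motions. Let $\gamma_t$ be the ordered Gaussian beta ensemble, with density proportional to $\prod_{i<j}|y_j-y_i|^\beta e^{-|y|^2/2t}$. It is known \cite{BF,Rosler98} that the process started at $a$ has law $e^{-|a|^2/2t}B_N(a/t,y)\gamma_t(dy)$ at time $t$, and that
\begin{equation}\label{Gauss}
\int B_N(a,y)B_N(x,y)\,\gamma_t(dy)=e^{t(|a|^2+|x|^2)/2}B_N(ta,x).
\end{equation}
Thus the bridge from $a$ to $x$ has at time $t$ a law proportional to
\begin{equation}\label{bridge-law}
B_N\Big(\frac at,y\Big)B_N\Big(\frac x{1-t},y\Big)\gamma_{t(1-t)}(dy).
\end{equation}

\subsection{Perturbations of rank one}
For $y\in\R^N$ and $s\in\R$, put
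\[
\ell_s(y)=\Ex\,e^{s\sum_jw_jy_j}=\bra{\cM_c(L_y),e^{sx}},
\]
where $w$ is the Dirichlet vector of the introduction. For $v\in[0,\infty)^N$, let $a[v]$ be the vector of zeros of $\prod_i(z-a_i)\cdot\big(1-\sum_iv_i/(z-a_i)\big)$. These are the eigenvalues of $\diag(a)+\sqrt v\sqrt v^{\,\top}$.

The next identity is the continuous form of the Pieri rule for Jack polynomials. We include a proof based on \eqref{corner}.

\begin{lemma}\label{lem:Pieri}
For $a,y\in\R^N$ and $s\ge0$, we have $\ell_s(y)B_N(a,y)=\Ex\,B_N(a[sw],y)$.
\end{lemma}

\begin{proof}
Fix $z>\max_jy_j$. We compute $B_{N+1}((a,M),(y,z))$ as $M\to\infty$ in two ways. Let $(w_0,\dots,w_N)$ be the weights in \eqref{corner}, with $w_0$ attached to the new entry. Put $v_j=Mw_j$ for $j\ge1$, and $\sigma=\sum_jv_j$. The law of $v$ is $K_M(1-\sigma/M)^{k-1}\rho(dv)$ on $\{\sigma<M\}$, where
\[
K_M=\frac{\Gamma((N+1)k)}{\Gamma(k)M^{Nk}},\qquad\rho(dv)=\prod_j\frac{v_j^{k-1}dv_j}{\Gamma(k)} .
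\]
Apply \eqref{corner} first with $u=M$ and then, after exchanging the arguments, with $u=z$. This gives
\[
\Ex\big[e^{-\sum_jv_j(z-y_j)}B_N(a,y')\big]=\Ex\big[e^{-z\sum_jv_j(1-a_j/M)}B_N(a',y)\big],
\]
where $y'\prec(y,z)$ and $a'\prec(a,M)$ are the corresponding zeros. For fixed $v$ we have $y'\to y$ and $a'\to a[v]$.

After sorting, $a'_i\ge a_i$ and $\sum_i(a_i'-a_i)=\sum_jv_j(1-a_j/M)$. So by \eqref{apriori}, both integrands are at most a constant times $e^{-(z-\max y)\sigma/2}$ for large $M$. Divide by $K_M$. The region $\sigma>M/2$ contributes an exponentially small amount, and dominated convergence applies to the rest. We obtain
\[
B_N(a,y)\int e^{-z\sigma+\sum_jv_jy_j}\rho(dv)=\int e^{-z\sigma}B_N(a[v],y)\,\rho(dv).
\]
In the coordinates $v=\sigma w$, the measure $\rho$ is the product of $\sigma^{c-1}d\sigma/\Gamma(c)$ and the Dirichlet law of $w$. The lemma follows from uniqueness of the Laplace transform in $\sigma$.
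\end{proof}

For $Q\in\cP([-R,R])$ and $r\ge0$, the analogue of \eqref{eta} is
\[
1-rG_Q(z)=\exp\Big(-\int\frac{\eta_{Q,r}(u)}{z-u}\,du\Big),
\]
with $0\le\eta_{Q,r}\le1$ supported in $[-R,R+r]$. By definition, $\bra{\tau_{Q,r},f}=\int f'\eta_{Q,r}$. As in Section~\ref{sect:system}, this is bounded and weakly continuous in $Q$. If $Q=\sum_iw_i\delta_{a_i}$, it equals $\sum_if(a[rw]_i)-\sum_if(a_i)$.

\subsection{Mean-field limit for bridges}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:bridge}}]
Fix $t\in(0,1)$ and $s\ge0$, and let $\Phi(s)$ be the right side of \eqref{bridge}.

Step 1: the mean. Put $Q_N=\sum_iw_i\delta_{a_i}$ and $a'=a[tsw]$. Then $(a/t)[sw]=a'/t$ and $|a'|^2-|a|^2=2tsY(Q_N)+t^2s^2$. Multiply \eqref{bridge-law} by $\ell_s(y)$, apply Lemma~\ref{lem:Pieri} to $B_N(a/t,y)$, and integrate using \eqref{Gauss}. This gives the exact formula
\[
\Phi_N(a,x):=\Ex\,\ell_s(\lambda(t))=\Ex[Z_N],\qquad
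Z_N=e^{t(1-t)s^2/2+(1-t)sY(Q_N)}\,\frac{B_N(a',x)}{B_N(a,x)} .
\]
The segment between the sorted vectors $a$ and $a'$ has $\ell^1$ length $ts$. Along it, the empirical measure stays within $W_1$ distance $ts/N$ of $L_a$. By \eqref{main2} and Lemma~\ref{lem:stable}, applied on $[-R-s,R+s]$,
\[
\log\frac{B_N(a',x)}{B_N(a,x)}=\sum_i\big(\chi(a_i')-\chi(a_i)\big)+o(1)=\bra{\tau_{Q_N,ts},\chi}+o(1),
\]
uniformly in $w$. Since $Q_N$ converges in law to $\DP(c\mu)$, we get $\Phi_N(a,x)\to\Phi(s)$.

Step 2: the variance. The same computation with one more factor $\ell_s(y)$ gives
\[
\Ex\,\ell_s(\lambda(t))^2=\Ex\big[Z_N\,\Phi_N(a',x)\big].
\]
Step 1 applies to every bounded sequence of initial vectors whose empirical measures tend to $\mu$. Hence $\Phi_N(a',x)\to\Phi(s)$ uniformly in $w$, and the second moment tends to $\Phi(s)^2$. Thus $\ell_s(\lambda(t))\to\Phi(s)$ in $L^2$.

Reflecting $a$, $x$ and $\lambda$ in the origin gives a finite deterministic limit $\Phi(s)$ for $s<0$ as well. The function $\Phi$ is a limit of convex functions, so it is continuous on $\R$.

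Step 3: inverting the transform. By passing to almost surely convergent subsequences, it suffices to consider deterministic vectors $y\in\R^N$ with $\ell_s(y)\to\Phi(s)$ for all rational $s$. Then $\cM_c(L_y)$ converges weakly, and with all moments, to a probability measure with Laplace transform $\Phi$. Since
\[
(c+1)\bra{\cM_c(L_y),x^2}=\bra{L_y,x^2}+c\bra{L_y,x}^2,
\]
the second moments of $L_y$ are bounded. So $(L_y)$ is tight, and we may pass to the limit in \eqref{MKR}. Every limit point $\mu_t$ therefore satisfies \eqref{bridge}. The Laplace transform on $[0,\infty)$ determines $\cM_c(\mu_t)$, and \eqref{MKR} then determines $\mu_t$.
\end{proof}

\begin{remark}
By Lemma~\ref{lem:Pieri}, Step 1 remains valid at $t=1$. It gives
\[
\bra{\cM_c(\nu),e^{sx}}=\Ex\exp\bra{\tau_{Q,s},\chi},\qquad s\ge0 .
\]
Thus $\nu$ is recovered explicitly from $\mu$ and $\chi$.
\end{remark}

\subsection{Large deviations}
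Under $\gamma_1$ with $\beta=2c/N$, the measure $L_y$ satisfies a large deviation principle in the weak topology, with speed $N$ \cite{GarciaZelada}. Its good rate function is
\[
\cJ_c(\nu)=\KL\big(\nu|\mathcal N(0,1)\big)-c\iint\log|x-y|\,d\nu(x)d\nu(y)-\text{const},
\]
with the constant chosen so that $\min\cJ_c=0$. It is infinite unless $\nu$ has a finite second moment.

\begin{corollary}\label{cor:LDP}
Let $\beta=2c/N$, and start the process at $a\in[-R,R]^N$ with $L_a\to\mu$. Then $L_{\lambda(1)}$ satisfies a large deviation principle for $W_1$, with speed $N$ and rate function
\[
\cJ_c(\nu)+\tfrac12\bra{\mu,x^2}-\cI_c(\mu,\nu).
\]
\end{corollary}

\begin{proof}
Under $\gamma_1$, the variable $|y|^2$ is chi-squared with $N+c(N-1)$ degrees of freedom. This gives exponential tightness for $W_1$, so the principle for $\gamma_1$ holds in that topology. The law of $\lambda(1)$ has density $\exp(F_N(a,y)-|a|^2/2)$ with respect to $\gamma_1$.

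By \eqref{apriori}, $N^{-1}F_N(a,y)$ is $R$-Lipschitz in $L_y$ for $W_1$. So $\cI_c(\mu,\cdot)$ extends $W_1$-continuously, and by truncation $N^{-1}F_N(a,y)\to\cI_c(\mu,\nu)$ whenever $L_y\to\nu$ in $W_1$. The bound $|F_N(a,y)|\le R\sqrt N|y|$ gives the moment condition in Varadhan's lemma, which yields the result.
\end{proof}

\section{Beyond high temperature}\label{sect:low}

We now prove Theorem~\ref{thm:low}. Unless stated otherwise, $\mu$ and $\nu$ are equivalent to the Lebesgue measure on $J=[u_-,u_+]$ and on $I$. The factor in Lemma~\ref{lem:T}(iii) tends to one in this scaling, so we need another source of strictness. It will come from the absolute continuity of $\mu$ and $\nu$.

\subsection{The limiting map}
For $p\in L^1(I)$ and $u\in\R$, let
\[
\Lambda_p(u)=\max_{P\in\cP(I)}\big\{uY(P)-H_p(P)-\KL(\nu|P)\big\}.
\]
The maximum is attained by upper semicontinuity. The function $\Lambda_p$ is convex and Lipschitz, and $|\Lambda_p-\Lambda_{\tilde p}|\le\|p-\tilde p\|_{L^1}$. Define $\Lambda^*_q$ in the same way from $\mu$ and $q\in L^1(J)$.

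The first part of the next lemma is a version of the known large deviation principle for Dirichlet processes \cite{GO}.

\begin{lemma}\label{lem:Lambda}
{\rm(i)} Let $\theta\to\infty$, and let $\alpha$ be measures on $I$ with $\alpha/\theta\to\nu$ weakly. Then, for $P\sim\DP(\alpha)$,
\[
\theta^{-1}\log\Ex\,e^{\theta(uY-H_p)}\to\Lambda_p(u)
\]
locally uniformly in $u$. Hence $T_\alpha(\theta p)(\theta u)\to\Lambda_p'(u)$ wherever this derivative exists.

{\rm(ii)} If $p_0\ne p_1$ in $L^1(I)$, then $\|\Lambda'_{p_0}-\Lambda'_{p_1}\|_{L^1(J)}<\|p_0-p_1\|_{L^1(I)}$.
\end{lemma}

\begin{proof}
(i) Put $\Psi=uY-H_p$. Cut $I$ into short intervals $A_l$, and let $\hat P=\sum_lP(A_l)\,\nu(\cdot|A_l)$. The vector $(P(A_l))$ is Dirichlet, with parameters asymptotic to $\theta\nu(A_l)$. Stirling's formula and Laplace's method give
\[
\theta^{-1}\log\Ex\,e^{\theta\Psi(\hat P)}\to\max_P\big\{\Psi(\hat P)-\KL(\nu|\hat P)\big\}.
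\]
We have $\KL(\nu|\hat P)\le\KL(\nu|P)$, and $\Psi(\hat P)-\Psi(P)$ tends to zero uniformly as the mesh tends to zero. This proves pointwise convergence. The remaining claims follow from convexity in $u$.

(ii) By (i) and Lemma~\ref{lem:T}(i), the map $p\mapsto\Lambda_p'$ reverses order. As before, we may therefore assume that $h=p_1-p_0\ge0$. Let $P$ be a maximizer for $\Lambda_{p_0}(u_+)$. Since $\Lambda_{p_0}(u_-)\ge\Lambda_{p_1}(u_-)$,
\[
\|\Lambda'_{p_0}-\Lambda'_{p_1}\|_{L^1(J)}\le\Lambda_{p_0}(u_+)-\Lambda_{p_1}(u_+)\le\int_Ih\,\eta_P .
\]
As $\KL(\nu|P)<\infty$, we have $\nu\ll P$. So the absolutely continuous part of $P$ has a positive density almost everywhere on $I$, that is, $\operatorname{Im}G_P(y+i0)<0$ there. By \eqref{eta}, the argument of $G_P(y+i0)$ is $-\pi\eta_P(y)$. Hence $\eta_P<1$ almost everywhere, and the inequality is strict.
\end{proof}

\subsection{Convergence of the gradient}
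Consider data $(N,k,\theta,a,x)$ with $\theta>0$, $a\in J^N$ and $x\in I^N$. Call them \emph{$\varepsilon$-good} if
\[
\max\big\{N^{-1},\ \theta^{-1},\ |Nk/\theta-1|,\ W_1(L_a,\mu),\ W_1(L_x,\nu)\big\}\le\varepsilon .
\]
Put $f_N(a,x)=\theta^{-1}F_N(\theta a,x)$. This is symmetric in its two arguments.

\begin{proposition}\label{prop:low}
The system \eqref{system-infty} has a Lipschitz solution $(\phi,\chi)$, unique up to the additive constant. As $\varepsilon\to0$, uniformly over $\varepsilon$-good data,
\begin{align}
\frac1N\sum_jx_j\,\partial_{x_j}f_N(a,x)&\to\bra{\nu,x\phi'},\label{lim1}\\
f_N(a,x)-f_{N-1}(a^-,x^-)-\chi(a_N)-\phi(x_N)&\to0 .\label{lim2}
\end{align}
\end{proposition}

\begin{proof}
Step 1: the barriers. For $u\in J$, let $\ov q_\varepsilon(u)$ and $\un q_\varepsilon(u)$ be the supremum and the infimum of $\partial_uf_N((a^-,u),x)$ over all $\varepsilon$-good data. Define $\ov p_\varepsilon$ and $\un p_\varepsilon$ on $I$ symmetrically. These functions are bounded, and they are non-decreasing by convexity. As $\varepsilon\downarrow0$ they converge monotonically, and hence in $L^1$, to limits $\un q\le\ov q$ and $\un p\le\ov p$.

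Fix $\varepsilon$. If $(N,k,\theta,a,x)$ is $\varepsilon'$-good with $\varepsilon'$ small enough, then $(N-1,k,\theta,a^-,y)$ is $\varepsilon$-good for all $y\prec x$. Therefore
\begin{equation}\label{box}
\un p_\varepsilon(y_j)\le\partial_{y_j}f_{N-1}(a^-,y)\le\ov p_\varepsilon(y_j),\qquad y\prec x .
\end{equation}
By \eqref{corner} and Lemma~\ref{lem:FKG},
\[
T_{\alpha_x}(\theta\ov p_\varepsilon)(\theta u)\le\partial_uf_N\big((a^-,u),x\big)\le T_{\alpha_x}(\theta\un p_\varepsilon)(\theta u).
\]
Let $\varepsilon'\to0$, using Lemma~\ref{lem:Lambda}(i), and then let $\varepsilon\to0$ along a sequence. We get $\Lambda'_{\ov p}\le\un q\le\ov q\le\Lambda'_{\un p}$ almost everywhere on $J$. The symmetric inequalities hold on $I$.

Step 2: the barriers close. If $\ov p\ne\un p$ in $L^1(I)$, then Lemma~\ref{lem:Lambda}(ii) gives
\[
\|\ov q-\un q\|_{L^1}<\|\ov p-\un p\|_{L^1}\le\|\ov q-\un q\|_{L^1},
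\]
a contradiction. So $p:=\ov p=\un p$ and $q:=\ov q=\un q$ almost everywhere, and
\[
q=\Lambda'_p,\qquad p=(\Lambda^*_q)' .
\]
By Lemma~\ref{lem:Lambda}(ii) again, these equations have no other solution. Let $\phi$ be a primitive of $p$, and define $\chi$ by the first equation of \eqref{system-infty}. Then $\chi'=q$, and the right side of the second equation is $\phi+C_0$ for some constant $C_0$.

Step 3: the two limits. Put $h_\varepsilon=\ov p_\varepsilon-\un p_\varepsilon$. For $\varepsilon$-good data we have $|\partial_{x_j}f_N-p(x_j)|\le h_\varepsilon(x_j)$. The functions $p$ and $h_\varepsilon$ are bounded and have only countably many discontinuities, and $\bra{\nu,h_\varepsilon}\to0$. This proves \eqref{lim1}.

Next, integrate \eqref{box} one coordinate at a time. The coordinates move in non-overlapping intervals, so
\[
\big|f_{N-1}(a^-,y)-f_{N-1}(a^-,x^-)-\phi(x_N)+\bra{\tau_P,\phi}\big|\le\|h_\varepsilon\|_{L^1(I)} .
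\]
Insert this into \eqref{ratio}, with $\theta a$ in place of $a$, and apply Lemma~\ref{lem:Lambda}(i). This proves \eqref{lim2}. The symmetric argument proves \eqref{lim2} with $\phi+C_0$ in place of $\phi$. Hence $C_0=0$, and $(\phi,\chi)$ solves \eqref{system-infty}.
\end{proof}

\subsection{The static formula}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:low}}]
(i) First let $\mu,\nu$ be as in this section, with $a\in J^N$, $x\in I^N$ and $\theta=c_N$. Write
\[
\frac{F_N(c_Na,x)}{Nc_N}=\int_0^1\frac1N\sum_jx_j(\partial_{x_j}f_N)(a,tx)\,dt .
\]
The integrand is bounded. For each $t\in(0,1]$ it converges, by \eqref{lim1} applied to $(\mu,D_t\nu)$. So the left side has a limit $\cI_\infty(\mu,\nu)$ which does not depend on the sequence $(\beta_N)$.

Such pairs $(\mu,\nu)$ are dense for $W_2$. By \eqref{apriori}, the left side is $W_2$-Lipschitz in $(L_a,L_x)$ on sets with bounded second moments, uniformly in $N$ and $\beta$. Hence the limit exists for all $\mu,\nu$ with finite second moments. The argument applies equally along a subsequence of values of $N$.

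Now let $c_n\to\infty$. By Theorem~\ref{thm:main}, we can choose $N_n\uparrow\infty$ and vectors $a,x\in\R^{N_n}$ with $L_a\to\mu$ and $L_x\to\nu$ in $W_2$ such that, for $k=c_n/N_n$,
\[
\big|N_n^{-1}F_{N_n}(c_na,x)-\cI_{c_n}(D_{c_n}\mu,\nu)\big|\le1 .
\]
Dividing by $c_n$ shows that $\cI_{c_n}(D_{c_n}\mu,\nu)/c_n\to\cI_\infty(\mu,\nu)$.

(ii) Existence and uniqueness are contained in Proposition~\ref{prop:low}, so only \eqref{static} remains. Take $k=1$. Choose sequences $(a_n)$ in $J$ and $(x_n)$ in $I$ whose empirical measures converge to $\mu$ and $\nu$, and let
\[
A(n,\theta)=F_n\big(\theta(a_1,\dots,a_n),(x_1,\dots,x_n)\big).
\]
Fix a small $\delta>0$ and put $M=\lceil(1-\delta)N\rceil$. By (i),
\[
N^{-2}\big(A(N,N)-A(M,M)\big)\to(2\delta-\delta^2)\,\cI_\infty(\mu,\nu).
\]

We evaluate the same difference in a second way. For large $N$, all data with $n,\theta\in[M,N]$ are $2\delta$-good. In the next two displays, $o(\delta)$ refers to letting first $N\to\infty$ and then $\delta\to0$. Summing \eqref{lim2} over $M<n\le N$, with $\theta=N$, gives
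\[
N^{-2}\big(A(N,N)-A(M,N)\big)=\delta\big(\bra{\mu,\chi}+\bra{\nu,\phi}\big)+o(\delta).
\]
Also $\partial_\theta A(M,\theta)=\sum_jx_j\partial_{x_j}f_M$. Integrating \eqref{lim1} over $M\le\theta\le N$ gives
\[
N^{-2}\big(A(M,N)-A(M,M)\big)=\delta\bra{\nu,x\phi'}+o(\delta).
\]
Adding the last two displays, dividing by $\delta$ and letting $\delta\to0$, we obtain \eqref{static}.
\end{proof}

\end{document}
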